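# On the size of the singular sets of solutions of the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the largest possible Hausdorff dimension of the singular set of a solution of the complex Monge–Ampère equation with smooth, positive density in $\mathbb{C}^n$. For Hölder continuous solutions, this set has zero $(2n-1)$-dimensional measure, and the exponent is optimal. For solutions which are merely continuous, it can have dimension $2n$.

**1 - Introduction.** Convex solutions of the real Monge–Ampère equation with smooth, positive density may be singular, but their singular sets are small. They are smooth wherever they are strictly convex (see [7] and [23]), and Mooney proved in [21] that, in $\mathbb{R}^m$, the remaining points form a set of zero $(m-1)$-dimensional Hausdorff measure. In this note, we decide whether Mooney's theorem holds for the complex Monge–Ampère equation. We will see that it does for Hölder continuous solutions, and that it fails for continuous ones.

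We first fix some terminology. Let $\Omega$ be an open subset of $\mathbb{C}^n$, with $n\geqslant2$, and let $f:\Omega\to]0,\infty[$ be smooth. We normalize $dd^c$ so that $(dd^cu)^n=\det(u_{j\bar k})\,dV$ for smooth $u$. By a *solution*, we mean a continuous, plurisubharmonic (psh) function $u$ which satisfies
$$(dd^cu)^n=f\,dV\tag{1}$$
in the sense of Bedford–Taylor [2]. A point is *regular* whenever $u$ is smooth in some neighbourhood of it, and *singular* otherwise. Let $\mathrm{Sing}(u)$ denote the relatively closed set of singular points.

**Theorem 1.1, Sharp partial regularity**

*Every locally Hölder continuous solution $u$ satisfies*
$$\mathcal{H}^{2n-1}(\mathrm{Sing}(u))=0\ .\tag{2}$$
*Furthermore, for every $n\geqslant2$, there exists a Hölder continuous solution, with $f=1$, whose singular set has Hausdorff dimension $2n-1$.*

**Remark 1.1.** The Hölder exponent may be arbitrarily small. For $n\geqslant3$, optimality of the exponent $2n-1$ also follows from the real examples of [21], but these do not exist for $n=2$.

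As in [21], this has the following consequence.

**Corollary 1.2, Unique continuation**

*If $\Omega$ is connected, then any two locally Hölder continuous solutions of (1) which agree on a non-empty open set agree everywhere.*

These results are proven in Section 5. Our second theorem shows that, when Hölder continuity is weakened to continuity, no bound on the dimension survives. By a *gauge*, we mean a continuous, increasing function $h:]0,1]\to]0,\infty[$ which tends to $0$ at $0$. Let $\mathcal{H}^h$ denote the corresponding Hausdorff measure.

**Theorem 1.3, Singular sets of full dimension**

*Let $B\subseteq\mathbb{C}^n$ be the unit ball, let $f$ be smooth and positive on $\overline B$, and let $h$ be a gauge such that $h(r)/r^{2n}\to\infty$ as $r\to0$. For a dense set of boundary data in $C^0(\partial B)$, the solution $u\in C^0(\overline B)$ of the Dirichlet problem for (1) satisfies*
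$$\mathcal{H}^h(\mathrm{Sing}(u))>0\ .\tag{3}$$
*In particular, there exist solutions with $f=1$ whose singular sets have Hausdorff dimension $2n$.*

Theorem 1.3 is proven in Section 6.

Earlier work on the singularities of (1) consists mainly of examples and of criteria for their absence. Solutions singular along complex subspaces were found by Błocki [4] and He [16]. Wang–Wang [30], [31] constructed further examples, some not even Dini continuous. In the other direction, solutions are smooth when they lie in $W^{2,p}$ for $p>n(n-1)$ (see [6], and also [12]), or in $C^{1,\beta}$ for $\beta$ close to $1$ (see [20]), and the optimal range $\beta>1-2/n$ was recently obtained in [14]. Interior estimates under additional hypotheses on the solution are given in [9] and [17]. Mooney's theorem has been extended to convex solutions of real $k$-Hessian equations in [18]. We know of no published bound for the dimension of the singular set in the complex case, nor of any published continuous solution for which this dimension exceeds $2n-1$.

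Our strategy comes from the work [27] of Smith on convex hypersurfaces of constant curvature. He converts the Pogorelov-type estimate of [26] into a geometric description of singular points: they lie on a convex hull of boundary data. We show in Lemma 5.1 that a Hölder continuous solution is likewise singular precisely where it touches the psh hull of its boundary values. The logarithm of the largest principal curvature is replaced here by a function built from mean values, which we study in Section 4. An energy estimate then bounds the size of the contact set. Theorem 1.3 uses the same correspondence in reverse: we force singularities to appear by manipulating a family of hulls.

**2 - Acknowledgements.** Besides the strategy of [27], we have borrowed the following ideas. Localizing a Pogorelov estimate by an admissible function is due to Chou–Wang [10]. The proof of Lemma 3.1 is the argument of Cheng–Yau, as used by Błocki in [5]. The regularization of Section 4 is Kiselman's transform [19], in the form used by Demailly [13] and Berman–Demailly [3]. The energy estimate of Lemma 5.2 is modelled on Moser's [22]. Producing singularities from a subsolution which degenerates over a Cantor set follows Mooney [21]. Finally, the scaling used in Lemma 6.3 is the critical scaling for perforated planar domains of Cioranescu–Murat [11].

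**3 - Solutions and their hulls.** Let $B$ be an open ball, and suppose that $f$ is smooth and positive on $\overline B$. Let $\mathrm{PSH}(\overline B)$ denote the set of continuous functions on $\overline B$ which are psh in $B$. By dilating and mollifying, each of these is a uniform limit of smooth, strictly psh functions. We write $|A|$ for the Lebesgue measure of $A$. We will use the following standard facts.

(a) If $u,w\in\mathrm{PSH}(\overline B)$, if $(dd^cw)^n\geqslant(dd^cu)^n$, and if $w\leqslant u$ on $\partial B$, then $w\leqslant u$ (the comparison principle, see [2]).

(b) The operator $(dd^c\cdot)^n$ is superadditive, and is weakly continuous under uniform limits. The local masses of products $dd^cu_1\wedge\cdots\wedge dd^cu_k$ of continuous psh functions are bounded in terms of their uniform norms (the Chern–Levine–Nirenberg inequality, see [2]).

(c) The Dirichlet problem with continuous boundary data and continuous, non-negative density has a unique solution in $\mathrm{PSH}(\overline B)$. This solution is Hölder continuous if the boundary data is Hölder continuous and the density is $1$ (see [2]). It is smooth on $\overline B$ if the data are smooth and the density is positive (see [8]).

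(d) The largest psh minorant of a continuous function on $\overline B$ lies in $\mathrm{PSH}(\overline B)$ (see [29]).

By (a) and (c), every solution in $\mathrm{PSH}(\overline B)$ is a uniform limit of solutions which are smooth on $\overline B$.

Given $u\in\mathrm{PSH}(\overline B)$, we define its *hull* $\hat u\in\mathrm{PSH}(\overline B)$ by
$$(dd^c\hat u)^n=0\ ,\qquad\hat u|_{\partial B}=u|_{\partial B}\ .\tag{4}$$
This is the largest psh function whose boundary values do not exceed those of $u$. In the real case, its graph would be the lower boundary of the convex hull of the graph of $u|_{\partial B}$.

We will use the maximum principle in the following quantitative form.

**Lemma 3.1**

*Let $r$ denote the radius of $B$, let $u\in\mathrm{PSH}(\overline B)$ be a solution, let $w\in\mathrm{PSH}(\overline B)$, and let $a,b>0$. Suppose either that $a=b$, or that $w$ is smooth with $\det(w_{j\bar k})^{1/n}\geqslant(a-b)f^{1/n}$. Denote $\Phi:=w-au$. If $0<m<\max_{\overline B}\Phi-\max_{\partial B}\Phi$, then*
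$$\big|\{\Phi>\max\nolimits_{\overline B}\Phi-m\}\big|\geqslant c\left(\frac{m}{br}\right)^{2n}\ ,\tag{5}$$
*where $c>0$ only depends on $n$ and $\sup f$.*

**Proof:** By uniform approximation, it suffices to suppose that $u$ and $w$ are smooth, and to bound from below the measure of
$$A:=\{z\in B\mid\Phi(z)\geqslant\max\Phi-m/2\ ,\ D^2\Phi(z)\leqslant0\}\ .$$
For $p\in\mathbb{R}^{2n}$ with $|p|<m/4r$, the function $\Phi-\langle p,\cdot\rangle$ attains its maximum at a point of $A$. Thus $\nabla\Phi(A)$ contains the ball of radius $m/4r$. Over $A$, Minkowski's determinant inequality, applied to $au=w+(-\Phi)$, yields $\det(-\Phi_{j\bar k})\leqslant b^nf$. The same inequality, applied to $-D^2\Phi$ and its conjugate by the complex structure, yields
$$|\det D^2\Phi|\leqslant4^n\det(-\Phi_{j\bar k})^2\leqslant4^nb^{2n}f^2\ .$$
The result follows by the area formula. $\square$

**Lemma 3.2**

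*Let $u$ be a smooth solution on an open set $V$, and let $N\subseteq V$ be compact. There exist $\delta,C>0$ such that every smooth solution $u'$ on $V$ with $|u'-u|<\delta$ satisfies $C^{-1}\mathrm{Id}\leqslant(u'_{j\bar k})\leqslant C\,\mathrm{Id}$ over $N$.*

**Proof:** We use Savin's small perturbation theorem (Theorem 1.1 of [25]). Let $\mathcal{F}(M,z)$ be degenerate elliptic, with $\mathcal{F}(0,z)=0$, and suppose that it is $C^2$ and uniformly elliptic for $M$ near $0$, uniformly in $z$. The theorem states that solutions of $\mathcal{F}(D^2v,z)=0$ in a ball, with sufficiently small uniform norm, satisfy a uniform $C^2$ bound over the concentric ball of half the radius.

We apply this to $v:=u'-u$ and the equation $\det_+(u_{j\bar k}+v_{j\bar k})-f=0$, where $\det_+$ equals $\det$ on non-negative matrices and vanishes elsewhere. This yields the upper bound, and the lower bound follows by (1). $\square$

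**4 - Controlling the mean values.** Throughout this section, $u$ is a locally Hölder continuous solution in $\Omega$. Let $\nu$ be a probability measure on $\mathbb{C}^n$ whose density is smooth, radial, and positive precisely on the open unit ball. Denote
$$u_\rho(z):=\int u(z+\rho\zeta)\,d\nu(\zeta)\ .$$
Recall that $u_\rho\geqslant u$, and that $u_\rho(z)$ is smooth in $(z,\rho)$, and is convex and non-decreasing in $\log\rho$.

For $\epsilon\in]0,1[$, for $z$ at distance greater than $2\epsilon$ from $\partial\Omega$, and for $s\leqslant\log\epsilon$, define
$$F(z,s):=u_{e^s}(z)+e^{2s}+\epsilon^2(\log\epsilon-s)\ .\tag{6}$$
Note that $F_{ss}>0$, that $F\to+\infty$ as $s\to-\infty$, and that $F_s>0$ at $s=\log\epsilon$. Thus $F(z,\cdot)$ has a unique minimum point $\sigma(z)<\log\epsilon$, which is smooth in $z$ by the implicit function theorem. We define
$$U_\epsilon(z):=F(z,\sigma(z))\ ,\qquad T_\epsilon:=\frac{U_\epsilon-u}{\epsilon^2|\log\epsilon|}\geqslant0\ .\tag{7}$$

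The smooth function $U_\epsilon$ is almost a subsolution.

**Lemma 4.1**

*The function $U_\epsilon$ is psh. Over any compact subset of $\Omega$, there exists $C>0$ such that, for all small $\epsilon$,*
$$\det\big((U_\epsilon)_{j\bar k}\big)^{1/n}\geqslant(1-C\epsilon^2)f^{1/n}\ .\tag{8}$$

**Proof:** Fix $z_0$, and denote $\rho:=e^{\sigma(z_0)}<\epsilon$. Let $l$ be the holomorphic affine function such that $l(z_0)=\sigma(z_0)$ and $\mathrm{Re}(l)$ agrees with $\sigma$ to first order at $z_0$. Since $F_s(z,\sigma(z))=0$,
$$F(z,\mathrm{Re}(l(z)))=U_\epsilon(z)+O(|z-z_0|^4)\ .$$
Since $\nu$ is radial, the left-hand side is the sum of $|e^l|^2$, a pluriharmonic function, and the psh function
$$G(z):=\int u(z+e^{l(z)}\zeta)\,d\nu(\zeta)\ .$$
It thus suffices to estimate $\det(G_{j\bar k})$ at $z_0$.

Suppose first that $u$ is smooth. The holomorphic map $z\mapsto z+e^{l(z)}\zeta$ has jacobian determinant $1+\rho\,dl(\zeta)$ at $z_0$. Concavity of $\det^{1/n}$ and Jensen's inequality therefore yield
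$$\log\det(G_{j\bar k})(z_0)\geqslant\int\log f(z_0+\rho\zeta)\,d\nu+2\int\log|1+\rho\,dl(\zeta)|\,d\nu\geqslant\log f(z_0)-C\epsilon^2\ .\tag{9}$$
Here the first integral is estimated using Taylor's theorem and the symmetry of $\nu$, and the second is non-negative by the sub-mean value property.

In general, we keep $l$ fixed and approximate $u$ uniformly by smooth solutions on the ball of radius $2\epsilon$ about $z_0$. Since $G$ is the integral of $u$ against a smooth kernel, its derivatives converge, and (9) persists. $\square$

Consider now the upper semicontinuous function
$$T(z):=\limsup_{\epsilon\to0,\ y\to z}T_\epsilon(y)\ .\tag{10}$$

**Lemma 4.2**

*Denote $\theta:=1/(10n)$.*

*(1) $T_\epsilon\to0$ in $L^1_{\mathrm{loc}}$;*

*(2) $T$ is locally bounded;*

*(3) $T=0$ at every regular point; and*

*(4) $T\geqslant\theta$ at every singular point.*

**Remark 4.1.** Hölder continuity is only used to prove Item (2).

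**Proof:** Setting $s=\log\epsilon$ in (6) yields $U_\epsilon-u\leqslant u_\epsilon-u+\epsilon^2$. This proves Item (3). It also proves Item (1) since, for every test function $\chi\geqslant0$,
$$\int\chi(u_\epsilon-u)\,dV=\int u(\chi_\epsilon-\chi)\,dV=O(\epsilon^2)\ .$$
Where $u$ is $\alpha$-Hölder, setting $e^s=\epsilon^{2/\alpha}$ yields $T\leqslant2/\alpha$, which proves Item (2).

Suppose now that $T(z_0)<\theta$. Then $T_\epsilon<\theta$ over a fixed neighbourhood of $z_0$, for all small $\epsilon$. At any point $z$ of this neighbourhood, with $\rho:=e^{\sigma(z)}$,
$$(u_\rho-u)+\rho^2+\epsilon^2\log(\epsilon/\rho)<\theta\epsilon^2|\log\epsilon|\ .$$
All three terms are non-negative. Thus $\rho>r:=\epsilon^{1+\theta}$, and so $u_r-u\leqslant\theta\epsilon^2|\log\epsilon|$. Denote $\beta:=1-1/(5n)$. Since $2/(1+\theta)>1+\beta$, it follows that $u_r-u\leqslant r^{1+\beta}$ near $z_0$, for all small $r$.

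By Jensen's formula, the measure $\Delta u$ therefore gives mass $O(r^{2n-1+\beta})$ to every ball of radius $r$ near $z_0$. Summing over dyadic annuli shows that the newtonian potential of such a measure is $C^{1,\beta}$. Hence $u$ is $C^{1,\beta}$ near $z_0$.

By Theorem 1.2 of [20], a solution with positive $C^\alpha$ density which is $C^{1,\beta}$ for some $\beta>1-\alpha/(n(2+\alpha)-1)$ is $C^{2,\alpha}$. This applies with $\alpha=1/2$. By Schauder theory, $z_0$ is regular, and Item (4) follows. $\square$

**5 - Hölder continuous solutions.** We now prove Theorem 1.1. We first locate the singular set, then estimate its size, and finally construct the example. The following result plays the role of Lemma 5.3 of [27].

**Lemma 5.1**

*Let $u$ be a locally Hölder continuous solution in $\Omega$, let $B$ be a ball with $\overline B\subseteq\Omega$, and let $\hat u$ denote the hull of $u$ in $B$. Then*
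$$\mathrm{Sing}(u)\cap B=\{z\in B\mid\hat u(z)=u(z)\}\ .\tag{11}$$

**Proof:** If $z\in B$ is regular, then $u$ remains psh upon adding a small bump function supported near $z$, so that $\hat u(z)>u(z)$.

Conversely, denote $S:=\mathrm{Sing}(u)\cap\overline B$, and suppose that $\hat u>u$ at some point of $S$. Approximating $\hat u$ yields a smooth, strictly psh function $w$ on $\overline B$ such that
$$\max_S(w-u)>\max_{\partial B}(w-u)\ .$$
Denote $v:=\lambda(w-u)$. Since $T$ is bounded on $\overline B$, we may choose $\lambda>0$ so large that $T+v$ attains its maximum over $S$ at some point $z_0\in B$. Upon subtracting a small multiple of $|z-z_0|^2$ from $w$, we may suppose that $z_0$ is the only such point.

Let $B'$ be a ball about $z_0$, with closure in $B$, over which $v$ has oscillation less than $\theta/4$. Then $T+v<(T+v)(z_0)$ on $\partial B'$. Indeed, this holds at singular points by the choice of $z_0$, and at regular points by Items (3) and (4) of Lemma 4.2. By semicontinuity, there exists $m\in]0,\theta/4[$ such that
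$$\max_{\partial B'}(T+v)<(T+v)(z_0)-2m\ .$$
Choose $\epsilon_i\to0$ and $z_i\to z_0$ such that $T_{\epsilon_i}(z_i)\to T(z_0)$, and denote $\Phi_i:=T_{\epsilon_i}+v$. By (10) and compactness of $\partial B'$, for large $i$,
$$\Phi_i(z_i)>\max_{\partial B'}\Phi_i+m\ ,\qquad T_{\epsilon_i}(z_i)>3\theta/4\ .\tag{12}$$
With $\delta_i:=\epsilon_i^2|\log\epsilon_i|$, we have $\Phi_i=w_i-a_iu$, where
$$w_i:=\delta_i^{-1}U_{\epsilon_i}+\lambda w\ ,\qquad a_i:=\delta_i^{-1}+\lambda\ .$$
By (8), for large $i$,
$$\det\big((w_i)_{j\bar k}\big)^{1/n}\geqslant(\delta_i^{-1}-1)f^{1/n}\ .$$
Lemma 3.1 thus applies on $B'$ with $b:=\lambda+1$, which does not depend on $i$. The sets $B'\cap\{\Phi_i>\Phi_i(z_i)-m\}$ therefore have measure bounded away from zero. However, by (12), $T_{\epsilon_i}>\theta/4$ over these sets. This contradicts Item (1) of Lemma 4.2. $\square$

**Lemma 5.2**

*For every solution $u\in\mathrm{PSH}(\overline B)$, the set $\{z\in B\mid\hat u(z)=u(z)\}$ is $\mathcal{H}^{2n-1}$-null.*

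**Proof:** Choose smooth functions on $\partial B$ converging uniformly to $u$. For $i\geqslant2$, let $u_i$ and $w_i$ denote the smooth psh functions which have the $i$-th of these as boundary values, and which have densities $f$ and $f/i$ respectively. By (a) and (b), $u_i\to u$ and $w_i\to\hat u$ uniformly, and $v_i:=w_i-u_i\geqslant0$. The closed, positive form
$$\Theta:=\sum_{k=0}^{n-1}(dd^cu_i)^k\wedge(dd^cw_i)^{n-1-k}$$
satisfies
$$dd^cv_i\wedge\Theta=(dd^cw_i)^n-(dd^cu_i)^n\leqslant-\tfrac12f\,dV\ .$$
For $t\in]0,1/2[$, the function $g:=\log(v_i+t)$ therefore satisfies
$$dg\wedge d^cg\wedge\Theta+\frac{f\,dV}{2(v_i+t)}\leqslant-dd^cg\wedge\Theta\ .$$

Let $K\subseteq B$ be a compact set on which $\hat u=u$, and let $\chi:B\to[0,1]$ be a test function equal to $1$ near $K$. Multiplying by $\chi^2$, integrating by parts, and applying the Cauchy–Schwarz inequality, we obtain
$$\int\chi^2dg\wedge d^cg\wedge\Theta+\int\frac{\chi^2f}{v_i+t}\,dV\leqslant4\int d\chi\wedge d^c\chi\wedge\Theta\leqslant C\ .\tag{13}$$
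The last inequality follows from (b). Here and below, $C$ is independent of $i$ and $t$.

Since the eigenvalues of the complex hessian of $u_i$ are bounded by $\Delta u_i$,
$$dg\wedge d^cg\wedge\Theta\geqslant dg\wedge d^cg\wedge(dd^cu_i)^{n-1}\geqslant\frac{|\nabla g|^2}{C\Delta u_i}\,dV\ .$$
Hence, by (13) and (b),
$$\int\chi|\nabla g|\,dV\leqslant\left(\int\chi^2\frac{|\nabla g|^2}{\Delta u_i}\,dV\right)^{1/2}\left(\int_{\mathrm{Supp}(\chi)}\Delta u_i\,dV\right)^{1/2}\leqslant C\ .$$
Since $|\log x|\leqslant x+1/x$, (13) also yields $\int\chi^2|g|\,dV\leqslant C$. The test function $\psi:=\chi^3g/\log(2t)$ thus satisfies
$$\int|\nabla\psi|\,dV\leqslant\frac{C}{|\log(2t)|}\ .$$

Given $t$, choose $i$ such that $v_i<t$ near $K$. Then $\psi>1$ near $K$. Letting $t$ tend to $0$, we see that $K$ has zero $1$-capacity. By Section 5.6.3 of [15], a compact subset of $\mathbb{R}^{2n}$ has zero $1$-capacity if and only if it is $\mathcal{H}^{2n-1}$-null. Since $K$ is arbitrary, the result follows. $\square$

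**Lemma 5.3**

*Let $B$ be the ball of radius $2$ about the origin. There exists a Hölder continuous solution on $B$, with $f=1$, whose singular set has Hausdorff dimension at least $2n-1$.*

**Proof:** Starting from $[0,1]^2\subseteq\mathbb{C}$, replace every square, at the $k$-th step, by its four corner squares of side $\ell_k:=4^{-k}(k+1)^{-2}$. Let $E$ denote the resulting Cantor set. A disk of radius $2\ell_k$ meets a bounded number of squares of the $k$-th generation, so that $E$ has dimension $1$ by the mass distribution principle.

Let $\varrho$ be a regularized distance to $E$ (see Chapter VI of [28]). This is a Lipschitz function comparable to $\mathrm{dist}(\cdot,E)$, which is smooth away from $E$, where it satisfies $|D^2\varrho|\leqslant C/\varrho$.

Let $D$ be a disk of radius $\ell_k$. For $j\geqslant k$, the points of $D$ within $\ell_j$ of $E$ form a set of area at most $C4^{j-k}\ell_j^2$. Hence
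$$\int_D\frac{1}{\varrho}\leqslant C\sum_{j\geqslant k}4^{j-k}\ell_j\leqslant C4^{-k}\leqslant C\ell_{k+1}^{1/2}\ .$$
Taking a logarithmic potential thus yields a Hölder continuous function $p$ such that $p_{\zeta\bar\zeta}=1/\varrho$ on $\{|\zeta|<3\}$. Furthermore, the $\ell_k$-neighbourhood of $E$ has area $o(\ell_k)$. Since $\nabla\varrho$ is bounded, cutting off over this neighbourhood shows that $\varrho\in W^{2,1}_{\mathrm{loc}}(\mathbb{C})$.

For $A>0$, consider the Hölder continuous function
$$w(z):=\varrho(z_n)|z_1|^2+\sum_{1<j<n}|z_j|^2+Ap(z_n)\ .$$
Its distributional complex hessian is locally integrable. Away from the null set $Z:=\{z_n\in E\}$, it is smooth, with $w_{1\bar1}=\varrho>0$, and
$$\det(w_{j\bar k})=A+|z_1|^2\big(\varrho\varrho_{\zeta\bar\zeta}-|\varrho_\zeta|^2\big)\geqslant A-C\ .$$
For large $A$, it follows that $w\in\mathrm{PSH}(\overline B)$ and $(dd^cw)^n\geqslant dV$.

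Let $u$ denote the solution with $f=1$ and the same boundary values as $w$. It is Hölder continuous by (c), and $u\geqslant w$ by (a). The function $w$ is constant along every complex line in $Z$ parallel to the $z_1$-axis. By the maximum principle, $u=w$ along these lines. Since smooth solutions are strictly psh, $Z\cap B\subseteq\mathrm{Sing}(u)$, and this set has dimension at least $2n-1$. $\square$

**Proof of Theorem 1.1:** Cover $\Omega$ by countably many balls with closures in $\Omega$. Lemmas 5.1 and 5.2 then yield (2). The second assertion follows from (2) and Lemma 5.3. $\square$

**Proof of Corollary 1.2:** The union of the two singular sets is relatively closed and $\mathcal{H}^{2n-1}$-null, so that its complement is connected and dense. Over this complement, the difference of the two solutions satisfies a homogeneous, linear, elliptic equation with smooth coefficients. Since it vanishes on an open set, it vanishes identically by Aronszajn's theorem [1]. $\square$

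**6 - Continuous solutions.** It remains to prove Theorem 1.3. Let $B$ be the unit ball, and let $\mathcal{S}$ denote the set of solutions which are smooth on $\overline B$. For $u\in\mathcal{S}$ and $t>0$, let $P_tu$ denote the largest psh minorant of $\min(u,\hat u-t)$. By (d), it is the largest element $w$ of $\mathrm{PSH}(\overline B)$ such that
$$w\leqslant u\text{ on }\overline B\ ,\qquad w\leqslant u-t\text{ on }\partial B\ .\tag{14}$$
We define
$$G_t(u):=\{z\in B\mid P_tu(z)<u(z)\}\ .\tag{15}$$
This set is open, and it contains every point of $B$ close enough to $\partial B$. For small $t$, it serves as an approximate singular set.

**Lemma 6.1**

*(1) If $u\in\mathcal{S}$ and $0<s<t$, then $\overline{G_s(u)}\cap B\subseteq G_t(u)$.*

*(2) If $u_i\in\mathcal{S}$ converges uniformly to $u$, if $t_i\to0$, and if $z_i\in G_{t_i}(u_i)$ converges to $z\in B$, then $z\in\mathrm{Sing}(u)$.*

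**Proof:** Choose $x\in B\setminus G_t(u)$, and denote $D:=u-P_tu$. For $y$ close to $x$, there is an automorphism $A$ of $B$, close to the identity in $C^\infty(\overline B)$, such that $A(y)=x$. Since $u$ is smooth and strictly psh on $\overline B$,
$$dd^c(D\circ A)\leqslant dd^c(u\circ A)\leqslant(t/s)\,dd^cu\ .$$
Thus $u-(s/t)D\circ A$ is psh. It satisfies (14) with $s$ in place of $t$, and it equals $u$ at $y$. Hence $y\notin G_s(u)$, which proves Item (1).

Suppose now that, in Item (2), $z$ is regular. By Lemma 3.2, for large $i$, the functions $u_i$ are uniformly strictly psh over some ball $B'\subseteq B$ about $z$. Let $\chi:B'\to[0,1]$ be a test function equal to $1$ near $z$. For large $i$, the function $u_i-t_i(1-\chi)$ is psh, satisfies (14) for $u_i$ and $t_i$, and equals $u_i$ at $z_i$. This contradicts $z_i\in G_{t_i}(u_i)$. $\square$

We next show that membership of $G_t(u)$ is detected by algebraic curves. Let $\Pi(r)$ denote the open polydisk of radius $r$ about the origin in $\mathbb{C}^n$.

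**Lemma 6.2**

*Let $u\in\mathcal{S}$ and $x\in G_t(u)$. There exist $r,\beta>0$, a polynomial curve $\gamma:\mathbb{C}\to\mathbb{C}^n$, and unit vectors $e_2,\cdots,e_n$, such that the map*
$$\Gamma(\xi):=\gamma(\xi_1)+\xi_2e_2+\cdots+\xi_ne_n$$
*has the following properties.*

*(1) $\Gamma(0)=x$, $D\Gamma(0)$ is invertible, and $\Gamma(\Pi(r))\subseteq B$.*

*(2) Let $\xi\in\Pi(r)$, and denote $X_\xi:=\{\Gamma(\zeta,\xi_2,\cdots,\xi_n)\mid\zeta\in\mathbb{C}\}$. If $w\in\mathrm{PSH}(\overline B)$ satisfies $w\leqslant u$ on $\overline B$ and $w\leqslant u-t$ on $X_\xi\cap\partial B$, then*
$$w(\Gamma(\xi))\leqslant u(\Gamma(\xi))-2\beta\ .\tag{16}$$

**Proof:** Define $\beta$ by $4\beta=u(x)-P_tu(x)$. For $R>1$, let $B_R$ denote the ball of radius $R$ about the origin, and denote $u^R(z):=u(z/R)$. Let $\psi$ be the upper semicontinuous function equal to $u^R$ on $\overline B$ and to $u^R-t$ on $B_R\setminus\overline B$, and let $W$ denote its largest psh minorant. The function $W(R\,\cdot)$ is bounded above by $u$ on $B$, and by $u-t$ near $\partial B$. It is therefore bounded above by $\hat u-t$, and so also by $P_tu$. We may thus fix $R$ so close to $1$ that
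$$|u^R-u|<\beta\text{ on }\overline B\ ,\qquad W(x)\leqslant P_tu(x/R)<u(x)-3\beta\ .$$

Poletsky's theorem [24] states that $W(x)$ is the infimum of the means of $\psi\circ\gamma$ over the unit circle, where $\gamma$ ranges over all maps into $B_R$ which are holomorphic near the closed unit disk $\overline{\mathbb{D}}$ and satisfy $\gamma(0)=x$. Choose such a map with mean less than $u(x)-3\beta$. By monotone convergence, this inequality also holds for some continuous function $\psi'\geqslant\psi$. By approximation, we may then suppose that $\gamma$ is polynomial, with $\gamma'(0)\neq0$.

Complete $\gamma'(0)$ to a basis using unit vectors $e_2,\cdots,e_n$, and denote $c_\xi(\zeta):=\Gamma(\zeta,\xi_2,\cdots,\xi_n)$. We choose $r<1$ so small that Item (1) holds and that, for all $\xi\in\Pi(r)$, $c_\xi(\overline{\mathbb{D}})\subseteq B_R$ and the Poisson integral of $\psi'\circ c_\xi$ at $\xi_1$ is less than $u(\Gamma(\xi))-3\beta$.

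Now let $w$ be as in Item (2). Define $q:\overline{\mathbb{D}}\to\mathbb{R}$ by
$$q:=\begin{cases}\max(w-\beta,\ u^R-t)\circ c_\xi&\text{where }c_\xi\in\overline B\ ,\\(u^R-t)\circ c_\xi&\text{elsewhere.}\end{cases}$$
Since $w-\beta<u^R-t$ on $X_\xi\cap\partial B$, this function is continuous and subharmonic. Since $q\leqslant\psi'\circ c_\xi$,
$$w(\Gamma(\xi))-\beta\leqslant q(\xi_1)<u(\Gamma(\xi))-3\beta\ ,$$
and (16) follows. $\square$

The following is the main step of the construction. We lower the boundary values of $u$ along very thin neighbourhoods of many algebraic hypersurfaces. This reduces the parameter in (15) from $4t$ to $3t$, over a set whose density is bounded below at an arbitrarily small scale.

**Lemma 6.3**

*Let $u\in\mathcal{S}$, let $t,\eta>0$, and let $K\subseteq G_{4t}(u)$ be compact. Denote $K':=K\setminus G_{3t}(u)$. There exists $\kappa\in]0,1[$ such that, for every sufficiently small $\ell>0$, there exists $u'\in\mathcal{S}$ with the following properties.*

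*(1) $u-t\leqslant u'\leqslant u$;*

*(2) $|G_{3t}(u)\setminus G_{3t}(u')|<\eta$; and*

*(3) $|Q\cap G_{3t}(u')|\geqslant\kappa|Q|$ for every cube $Q$ of side $\ell$ which meets $K'$.*

**Remark 6.1.** It is essential that $\kappa$ does not depend on $\ell$.

**Proof:** If $K'$ is empty, we take $u':=u$. Otherwise, by Lemma 6.1, the compact set $K'$ lies in the open set $V:=B\setminus\overline{G_t(u)}$, over which $P_tu=u$.

We apply Lemma 6.2, with $4t$ in place of $t$, at every point of $K'$. In each case, we reduce $r<1$ so that $\Gamma$ maps a neighbourhood of $\overline{\Pi(r)}$ biholomorphically into $V$. We then select finitely many triples $(\Gamma_p,r_p,\beta_p)$ such that the sets $\Gamma_p(\Pi(r_p/2))$ cover $K'$. Let $N\subseteq V$ denote the union of the compact sets $\Gamma_p(\overline{\Pi(r_p)})$, and let $\beta$ denote the least of the $\beta_p$. Let $e_{n,p}$ denote the last of the unit vectors defining $\Gamma_p$.

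We first construct $u'$. Any $n$ polynomials in $n-1$ variables are algebraically dependent, so there is a non-zero polynomial $H_p$ which vanishes on $\Gamma_p(\{\xi_n=0\})$. We normalize it so that $|H_p|\leqslant1$ and $|dH_p|\leqslant1$ on the closed ball of radius $2$. Given $M>1$ and $s\in]0,1[$, denote
$$L:=M/s^2\ ,\qquad\Lambda:=\{a\in s\mathbb{Z}^2\subseteq\mathbb{C}\mid|a|<1\}\ ,$$
and define
$$\varphi(z):=\frac1L\sum_p\sum_{a\in\Lambda}\log|H_p(z-ae_{n,p})|\ .\tag{17}$$
This function is psh, each summand is non-positive on $\overline B$, and $e^\varphi$ is continuous. Since $\Lambda$ has $O(s^{-2})$ elements, $\|\varphi\|_{L^1(B)}\leqslant C/M$. Here and below, $C$ is independent of $M$ and $s$.

Let $\chi:\partial B\to[0,1]$ be a smooth function equal to $1$ on $\{\varphi\leqslant-1\}$ and to $0$ on $\{\varphi\geqslant-1/2\}$. Let $u'\in\mathcal{S}$ be the solution with boundary values $u-t\chi$. By (a) and (b),
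$$u+t\max(2\varphi,-1)\leqslant u'\leqslant u\ .$$
This proves Item (1), and it also yields
$$\|u-u'\|_{L^1(B)}\leqslant C/M\ .\tag{18}$$

We now choose $M$. Since $P_{3t}u'\leqslant P_{3t}u$,
$$G_{3t}(u)\setminus G_{3t}(u')\subseteq\{0<u-P_{3t}u\leqslant u-u'\}\ .$$
By (18), Item (2) therefore holds for all large $M$, uniformly in $s$.

Next, $P_tu\leqslant u'$ on $\partial B$. If $\max(P_tu-u')>2m>0$, then Lemma 3.1, with $a=b=1$, together with (18), yields
$$cm^{2n}\leqslant|\{P_tu-u'>m\}|\leqslant|\{u-u'>m\}|\leqslant\frac{C}{Mm}\ .$$
Since $P_tu=u$ on $V$, it follows that $0\leqslant u-u'\leqslant CM^{-1/(2n+1)}$ on $V$. By Lemma 3.2, we may thus fix $M$ and $C_0$ such that, for all $s$, Item (2) holds and, over $N$,
$$u-u'\leqslant\beta\ ,\qquad(u'_{j\bar k})\leqslant C_0\,\mathrm{Id}\ .\tag{19}$$

It remains to prove Item (3). We fix $p$ and suppress it from the notation. Denote $w:=P_{3t}u'$ and $D:=u'-w\geqslant0$. Let $\xi\in\Pi(r)$ and $a\in\Lambda$ be such that $|\xi_n-a|\leqslant e^{-L}$. For $z\in X_\xi\cap\partial B$, we have $H(z-\xi_ne_n)=0$, so that $|H(z-ae_n)|\leqslant e^{-L}$, and thus $\varphi(z)\leqslant-1$. It follows that $w\leqslant u'-3t=u-4t$ on $X_\xi\cap\partial B$. By (16) and (19),
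$$D(\Gamma(\xi))\geqslant\beta\qquad\text{whenever }\xi\in\Pi(r)\text{ and }|\xi_n-a|\leqslant e^{-L}\ .\tag{20}$$

Choose $\tau\in]0,1/2[$, independently of $s$, such that
$$4C_0\tau^2<\beta\log(2)/M\ .$$
Suppose that $s$ is so small that $e^{-L}<\tau s$ and $s<r/8$. Fix $\xi_1,\cdots,\xi_{n-1}$ of modulus less than $r$, and fix $a\in\Lambda$ with $|a|<r-s$. Over the disk $\{|\xi_n-a|\leqslant2\tau s\}$, consider the function
$$g(\xi_n):=D(\Gamma(\xi))+C_0\big(4\tau^2s^2-|\xi_n-a|^2\big)\ .$$
Since $\Gamma$ is affine in $\xi_n$ and $w$ is psh, $g$ is superharmonic by (19). It is also non-negative and, by (20), it is at least $\beta$ on the concentric disk of radius $e^{-L}$. Over the annulus between these disks, the minimum principle yields
$$g(\xi_n)\geqslant\beta\,\frac{\log(2\tau s/|\xi_n-a|)}{\log(2\tau s\,e^L)}\ .$$
Consequently, whenever $|\xi_n-a|\leqslant\tau s$,
$$D(\Gamma(\xi))\geqslant\frac{\beta\log(2)}{L}-4C_0\tau^2s^2=s^2\left(\frac{\beta\log(2)}{M}-4C_0\tau^2\right)>0\ .$$
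We have thus shown that, for every $p$,
$$\Gamma_p\big(\{\xi\in\Pi(3r_p/4)\mid\mathrm{dist}(\xi_n,\Lambda)\leqslant\tau s\}\big)\subseteq G_{3t}(u')\ .\tag{21}$$

Finally, set $s:=c_1\ell$, where $c_1>0$ is a small constant depending only on the maps $\Gamma_p$. For small $\ell$, every cube $Q$ of side $\ell$ which meets $K'$ then contains the image, under some $\Gamma_p$, of a polydisk of radius $2s$ lying in $\Pi(3r_p/4)$. The last factor of this polydisk contains a disk of radius $\tau s$ about a point of $\Lambda$. By (21), $|Q\cap G_{3t}(u')|\geqslant c_2\tau^2\ell^{2n}$, where $c_2>0$ also depends only on the maps $\Gamma_p$. This proves Item (3). $\square$

**Proof of Theorem 1.3:** Choose $u_0\in\mathcal{S}$ and $t_0>0$, and denote $t_i:=(3/4)^it_0$. It suffices to find a solution which satisfies (3) and lies within $4t_0$ of $u_0$.

Let $\mu_0$ be a small multiple of Lebesgue measure on a closed ball in $G_{4t_0}(u_0)$. Let $B'$ be an open ball which contains its support and has closure in $B$, and denote $m_0:=\mu_0(B)/2$. We will construct solutions $u_i\in\mathcal{S}$, with $|u_{i+1}-u_i|\leqslant t_i$, and measures $\mu_i=g_i\,dV$, with $g_i$ bounded, such that

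(i) the support $K_i$ of $\mu_i$ is a compact subset of $G_{4t_i}(u_i)\cap B'$;

(ii) $\mu_i(B)>m_0$; and

(iii) $\mu_i(Q)\leqslant h(r)$ for every dyadic cube $Q$ of side $r\leqslant1$.

Since $h(r)/r^{2n}$ is bounded away from zero, these conditions hold for $i=0$, provided that the multiple is small enough.

Given $u_i$ and $\mu_i$, choose $\eta>0$ such that $\mu_i(B)-2\eta\|g_i\|_\infty>m_0$. Apply Lemma 6.3 to $u_i$, $t_i$, $\eta$ and $K_i$, thus obtaining $\kappa$. Now choose $\ell$ to be a power of $2$, so small that this lemma applies, that every cube of side $\ell$ meeting $K_i$ lies in $B'$, and that
$$(2/\kappa)\|g_i\|_\infty r^{2n}\leqslant h(r)\qquad\text{for all }r\leqslant\ell\ .\tag{22}$$
Let $u_{i+1}$ denote the resulting solution, and denote
$$G:=G_{3t_i}(u_{i+1})=G_{4t_{i+1}}(u_{i+1})\ .$$

We define $\mu_{i+1}$ as follows. In every dyadic cube $Q$ of side $\ell$ which meets $K_i'$, we spread the mass $\mu_i(Q)$ uniformly over a compact subset of $Q\cap G$ of measure at least $\kappa|Q|/2$. Over the union of the remaining cubes, $\mu_i$ is carried by $G_{3t_i}(u_i)$. There we restrict it to a compact subset of $G$, which, by Item (2) of Lemma 6.3, can be done with a loss of mass of at most $2\eta\|g_i\|_\infty$.

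Conditions (i) and (ii) then hold for $\mu_{i+1}$. Condition (iii) holds for dyadic cubes of side at least $\ell$, since their masses have not increased. It holds for smaller cubes by (22), since $\|g_{i+1}\|_\infty\leqslant(2/\kappa)\|g_i\|_\infty$. This completes the induction.

The sequence $(u_i)$ converges uniformly on $\overline B$ to a function $u$ with $|u-u_0|\leqslant4t_0$, and $u$ is a solution by (b). A subsequence of $(\mu_i)$ converges weakly to a measure $\mu$ on $\overline{B'}$ of mass at least $m_0$. Every point of the support of $\mu$ is a limit of points $z_i\in K_i$ along this subsequence. By Item (2) of Lemma 6.1, $\mu$ is therefore supported in $\mathrm{Sing}(u)$.

Any set of diameter $r\in]0,1]$ has a neighbourhood covered by a bounded number of dyadic cubes with side in $]r/2,r]$. By (iii), its $\mu$-measure is at most $Ch(r)$, and (3) follows by the mass distribution principle. The last assertion follows upon setting $h(r):=r^{2n}\log(e/r)$. $\square$

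**Remark 6.2.** Lemma 5.2 applies to these solutions, so Lemma 5.1 is false without Hölder continuity. Our construction gives no control over their moduli of continuity, and we do not determine the weakest modulus for which (2) holds.

**7 - Bibliography.**

[1] Aronszajn N., A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* **36** (1957), 235–249

[2] Bedford E., Taylor B. A., The Dirichlet problem for a complex Monge–Ampère equation, *Invent. Math.* **37** (1976), 1–44

[3] Berman R., Demailly J.-P., Regularity of plurisubharmonic upper envelopes in big cohomology classes, *Progr. Math.* **296** (2012), 39–66

[4] Błocki Z., On the regularity of the complex Monge–Ampère operator, *Contemp. Math.* **222** (1999), 181–189

[5] Błocki Z., On uniform estimate in Calabi–Yau theorem, *Sci. China Ser. A* **48** (2005), 244–247

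[6] Błocki Z., Dinew S., A local regularity of the complex Monge–Ampère equation, *Math. Ann.* **351** (2011), 411–416

[7] Caffarelli L., A localization property of viscosity solutions to the Monge–Ampère equation and their strict convexity, *Ann. of Math.* **131** (1990), 129–134

[8] Caffarelli L., Kohn J. J., Nirenberg L., Spruck J., The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* **38** (1985), 209–252

[9] Chen H., Hu J., Sheng L., Pogorelov interior estimates and a Liouville theorem for the complex Monge–Ampère equation, arXiv:2609.18265

[10] Chou K.-S., Wang X.-J., A variational theory of the Hessian equation, *Comm. Pure Appl. Math.* **54** (2001), 1029–1064

[11] Cioranescu D., Murat F., A strange term coming from nowhere, in *Topics in the mathematical modelling of composite materials*, Birkhäuser (1997), 45–93

[12] Collins T. C., Mooney C., Dimension of the minimum set for the real and complex Monge–Ampère equations in critical Sobolev spaces, *Anal. PDE* **10** (2017), 2031–2041

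[13] Demailly J.-P., Regularization of closed positive currents of type (1,1) by the flow of a Chern connection, in *Contributions to complex analysis and analytic geometry*, Vieweg (1994), 105–126

[14] Deng J., Hu J., Huang L., Liu J., Sheng L., Zhang X., An optimal interior $C^{2,\beta}$ estimate for the complex Monge–Ampère equation, arXiv:2611.41865

[15] Evans L. C., Gariepy R. F., *Measure theory and fine properties of functions*, CRC Press (1992)

[16] He W., On the regularity of the complex Monge–Ampère equations, *Proc. Amer. Math. Soc.* **140** (2012), 1719–1727

[17] Hu J., Sheng L., Interior $C^2$ estimates and a Liouville theorem for the complex Monge–Ampère equation under a quadratic lower bound, arXiv:2610.28375

[18] Hu X., Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions, arXiv:2607.28988

[19] Kiselman C. O., The partial Legendre transformation for plurisubharmonic functions, *Invent. Math.* **49** (1978), 137–148

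[20] Li C., Li J., Zhang X., A $C^{2,\alpha}$ estimate of the complex Monge–Ampère equation, *J. Funct. Anal.* **275** (2018), 149–169; arXiv:1705.08634

[21] Mooney C., Partial regularity for singular solutions to the Monge–Ampère equation, *Comm. Pure Appl. Math.* **68** (2015), 1066–1084

[22] Moser J., On Harnack's theorem for elliptic differential equations, *Comm. Pure Appl. Math.* **14** (1961), 577–591

[23] Pogorelov A. V., *The Minkowski multidimensional problem*, Winston (1978)

[24] Poletsky E. A., Plurisubharmonic functions as solutions of variational problems, *Proc. Sympos. Pure Math.* **52**, Part 1 (1991), 163–171

[25] Savin O., Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* **32** (2007), 557–578

[26] Sheng W., Urbas J., Wang X.-J., Interior curvature bounds for a class of curvature equations, *Duke Math. J.* **123** (2004), 235–264

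[27] Smith G., On the propagation of singularities of constant curvature, convex hypersurfaces, arXiv preprint (2024)

[28] Stein E. M., *Singular integrals and differentiability properties of functions*, Princeton University Press (1970)

[29] Walsh J. B., Continuity of envelopes of plurisubharmonic functions, *J. Math. Mech.* **18** (1968), 143–148

[30] Wang J., Wang W., Singular solutions to the complex Monge–Ampère equation, arXiv:2407.21667

[31] Wang J., Wang W., Singular solutions to the complex Monge–Ampère equation II, arXiv:2610.28606
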